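\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\E}{\mathsf{E}}
\newcommand{\Pp}{\mathsf{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator*{\av}{av}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Corol}[Th]{Corollary}
\newcommand{\pf}{\noindent\emph{Proof}. }
\newcommand{\qed}{\hfill$\blacksquare$\medskip}

\title{Eigenvalue distribution of the multi-dimensional Hatano--Nelson model with arbitrary site disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lattice Schr\"odinger operators with an imaginary vector potential and independent, identically distributed site energies are considered on a torus of dimension $d\ge2$. We prove that their eigenvalue distribution converges in probability, as the torus grows, to the Brown measure of the operator on $\Z^d$. The single-site law is only required to have a logarithmic moment. In particular it may be concentrated on two points, and neither the field nor the strength of the disorder is restricted. The main step shows that the smallest singular value is typically not exponentially small in the volume. It rests on a unique continuation estimate which holds for all approximate solutions at once.
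\end{abstract}

\section{Introduction}

Glue together the opposite faces of a cube of side $L$ in $\Z^d$, and attach a random number $q_x$ to each of the $N=L^d$ sites of the resulting torus $\Lambda$. Our subject is the $N\times N$ matrix $J_L$ defined by
\begin{equation}\label{J}
(J_L\psi)(x)=q_x\psi(x)-\sum_{j=1}^d\chi_j\big[e^{g_j}\psi(x+e_j)+e^{-g_j}\psi(x-e_j)\big].
\end{equation}
For $\chi_j=1$ and real $q_x$, $g_j$ this is the model of Hatano and Nelson \cite{HN}.

Dimension one is well understood. Goldsheid and Khoruzhenko \cite{GK} proved that the eigenvalues have a non-random limiting distribution. Its logarithmic potential is the larger of a constant and the potential of the density of states of a symmetric problem. Their theorem covers real stationary ergodic coefficients with logarithmic moments, and it needs no regularity of their law. Subsequent work treated the spacing of the complex eigenvalues \cite{GK2}, Jacobi matrices with complex entries \cite{GK3} and the real eigenvalues \cite{GS}, always for $d=1$.

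The method of \cite{GK} starts from a similarity transformation which makes $J_L$ symmetric up to a term of rank two. For $d\ge2$ the corresponding term has rank of order $L^{d-1}$ and exponentially large entries, and the method stops. One expects the eigenvalues of periodic samples to be distributed according to the Brown measure of the infinite system, see e.g.\ \cite{PIBB}. We know of no published proof of this for (\ref{J}) with $d\ge2$. In this paper we prove it for every $d\ge2$, every field $g$ and \emph{every} single-site law satisfying the moment condition of \cite{GK}.

By Girko's method \cite{Gi}, the question is one about the small singular values of $J_L-z$. A single singular value of size $e^{-cN}$ can change the answer, as a Jordan block shows. Such values can be excluded after adding a dense random matrix \cite{Sn,GWZ}, or when all entries are independent and identically distributed, even if the matrix is sparse \cite{SSS}. In (\ref{J}) only the diagonal is random, and the laws we chiefly have in mind are purely atomic. No entry can then be varied continuously. Suppose, for instance, that $q_x=\pm1$. It would not even be enough to know that changing any one sign destroys a near-singularity, for $J_L-z$ might be nearly singular exactly when the number of plus signs is even. Section \ref{s6} is needed to exclude behaviour of this kind.

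In the self-adjoint theory, Bernoulli potentials are handled through unique continuation. This idea is due to Bourgain and Kenig \cite{BK} and was carried over to lattices in \cite{DS,LZ,LLZ}; see also \cite{Full} on the supports of eigenfunctions. We borrow the idea, but prove our own estimate, suited to a generic complex $z$. To make it uniform over all solutions we use the mistake bounds of learning theory \cite{Li,Al}. The use of randomly pinned sites in Section \ref{s5} is modelled on the pinning technique for the rank of sparse matrices \cite{CO}.

The paper is arranged as follows. Section \ref{s2} contains the statements, Theorems \ref{th1} and \ref{th2}. Sections \ref{s3} and \ref{s4} show that approximate solutions are spread over almost the whole torus. Theorem \ref{th2} is proved in Sections \ref{s5} and \ref{s6}, and Theorem \ref{th1} in Section \ref{s7}. The results quoted from the literature are collected in the Appendix.

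\section{Main results}\label{s2}

We make two assumptions:
\begin{align}
&\text{$d\ge2$, and $\chi_j\ne0$ and $g_j$ are fixed complex numbers;}\label{a1}\\
&\text{$q_x$, $x\in\Z^d$, are i.i.d.\ complex random variables with }\E\log(1+|q_0|)<\infty.\label{a2}
\end{align}
We identify $\Lambda$ with $(-L/2,L/2]^d\cap\Z^d$. Let $\nu_L$ be the normalized counting measure of the eigenvalues of $J_L$, and $p_L(z)=N^{-1}\log|\det(J_L-z)|$ its potential.

Formula (\ref{J}) also defines a closed operator $J$ in $l^2(\Z^d)$. Let $\mu_z$ be the expectation of the spectral measure of $|J-z|$ at the vector $\delta_0$, and put
\begin{equation}\label{U}
U(z)=\int_{[0,\infty)}\log s\,d\mu_z(s),\qquad \nu=\frac1{2\pi}\Delta U .
\end{equation}
This $\nu$ is the Brown measure of $J$ \cite{Br,HS}.

\begin{Th}\label{th1}
Assume (\ref{a1}) -- (\ref{a2}). Then $\nu$ is a probability measure, and for every bounded continuous function $f$
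\[
\int_\C f\,d\nu_L\longrightarrow\int_\C f\,d\nu\qquad\text{in probability as }L\to\infty .
\]
Moreover, $\|p_L-U\|_{L^1(\D)}\to0$ in probability for every disk $\D$.
\end{Th}

The function $U$ takes over the role of the limiting potential of \cite{GK}. It is also an infimum of finite-volume averages, see (\ref{inf}).

Let $\sigma_1\le\dots\le\sigma_N$ be the singular values of $M=J_L-z$, and set
\[
n(t)=\#\{j:\sigma_j\le e^{-t}\},\qquad W=L^{d-1},\qquad\lambda=\log L .
\]

\begin{Th}\label{th2}
Assume (\ref{a1}) -- (\ref{a2}) and suppose that $q_0$ is not constant. Let $z$ be uniformly distributed in a disk $\D$, independently of $q$. Then each of the following holds with probability tending to one:
\begin{itemize}
\item[(a)] $n(L/\lambda)\le W\lambda^{-K}$, for any fixed $K$;
\item[(b)] $n(t)\le\lceil 20N/(t\lambda^2)\rceil$ for all $t\ge L\lambda^{K_0}$, where $K_0$ is a constant;
\item[(c)] $\sigma_1> e^{-\varepsilon N}$, for any fixed $\varepsilon>0$.
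\end{itemize}
\end{Th}

In some respects the one-dimensional theorem remains stronger. It gives almost sure convergence, allows ergodic coefficients including random hopping, and describes the support of the limit. We do not obtain these for $d\ge2$.

\medskip
\noindent{\bf Notation}. In Sections \ref{s3} -- \ref{s6} we work in the setting of Theorem \ref{th2}; $\Pp$ and $\E$ include the average over $z$, and $L$ is large. Positive constants $c,C$ may depend on the model and on $\D$. The symbol $\av$ denotes an arithmetic mean, by default over $\Lambda$; $|x|$ is the $l^1$ norm of a lattice vector; $1_X$ and $\Pi_\cE$ are the orthogonal projections onto $\C^X$ and onto a subspace $\cE$. The matrices $M^T$, $M^*$ and the reflections of $M$ in coordinate hyperplanes have the same form as $M$, so all results apply to them.

Fix $s_0\in(0,1)$ and $\rho<1$ such that $\Pp(|q_0-w|\le s_0)\le\rho$ for all $w\in\C$. Put
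\[
\kappa_x=\log(C_0+|q_x|),\qquad\Xi=\sum_{x\in\Lambda}\kappa_x ,
\]
where $C_0\ge4/s_0$ exceeds $\sup_\D|z|+\sum_{j,\pm}(|\chi_je^{\pm g_j}|+|\chi_je^{\pm g_j}|^{-1})$. Then $\E\Xi\le CN$. By Weyl's inequality, the singular values of a submatrix $A$ of $M$ with column set $X$ are dominated, term by term, by the ordered numbers $e^{\kappa_x}$, $x\in X$. So if $A$ is square and has $r$ singular values at most $e^{-t}$, then
\begin{equation}\label{had}
\log|\det A|\le-rt+\sum_{x\in X}\kappa_x .
\end{equation}
For a fixed polynomial $f$ of degree at most $m$ with leading coefficient $a$, factorization gives
\begin{equation}\label{pol}
\E\log^-|f(z)|\le Cm+\log^-|a| .
\end{equation}
When a site $x$ has been specified, a tilde means that $q_x$ is replaced by an independent copy $\tilde q_x=q_x+s$. Then $\Pp(|s|>s_0\mid\tilde q,z)\ge1-\rho$, and for all vectors $\phi,\psi$
\begin{equation}\label{flip}
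s\,\overline{\phi(x)}\,\psi(x)=\phi^*\tilde M\psi-(M^*\phi)^*\psi .
\end{equation}

\section{Unique continuation}\label{s3}

The aim of this section is Proposition \ref{uc}: the logarithm of the modulus of an approximate solution varies slowly.

Write $x=(x_1,x')$, call $\{x_1=k\}$ the $k$-th layer, and let $y\prec x$ mean $|x'-y'|<x_1-y_1$. The equation $(J-z)\psi=f$ on the layers $k\ge0$ determines $\psi$ recursively from its initial values on the layers $-1$ and $0$. The value $\psi(x)$ involves $q_y$ and $f(y)$ only for $y\prec x$.

Let $R(x,y)$ be the coefficient of $f(y)$ in $\psi(x)$. It involves $q_w$ only for $y\prec w\prec x$. It is a weighted sum over paths from $y+e_1$ to $x$ with steps $e_1$, $2e_1$ and $e_1\pm e_j$ ($j\ge2$), and only the steps $e_1$ carry a factor $q-z$. The paths with the most steps $e_1$ all have the same leading coefficient in $z$. Hence for $y\prec x$ the polynomial $R(x,y)$ has degree less than $x_1-y_1$ and leading coefficient of modulus at least $e^{-C(x_1-y_1)}$. Furthermore, if no two sites of a set $Y$ are related by $\prec$, then
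\begin{equation}\label{aff}
\psi(x)\ \text{is an affine function of $(q_y)_{y\in Y}$, with coefficients}\ -R(x,y)\psi(y).
\end{equation}

We first consider a single solution. Let $b$ be a large integer and
$B=\{x:x_1\in\{-1,0\},\ |x'|\le b\}$. We use two choices of a set $B'$ and numbers $D,\eta$:
\begin{itemize}
\item[(i)] $B'=\{De_1\}$, where $D\ge3b$, and $\eta=CD^{-1/4}$;
\item[(ii)] $B'=B+20be_1+a$, where $a\in\{0,e_1,\dots,e_d\}$, $D=21b$, and $\eta=Ce^{-cb}$.
\end{itemize}

\begin{Lemma}\label{one}
For $\Gamma\ge1$ let $\eta(z,\Gamma)$ be the supremum of
$\Pp(\max_{B'}|\psi|<e^{-\Gamma}\max_B|\psi|\mid z)$
over the solutions of $(J-z)\psi=0$ with non-random initial values. In both cases $\E\eta(z,\Gamma)\le\eta+D^C/\Gamma$.
\end{Lemma}

\pf Let $\theta=\Gamma/(4D+4)$. Let $G$ be the event that $\kappa_y\le\theta$ for all $y$, and $|R(x,y)|\ge e^{-\theta}$ for all $y\prec x$, in the box $[0,D]\times[-2D,2D]^{d-1}$. By (\ref{pol}) and Markov's inequality, $\Pp(G^c)\le D^C/\Gamma$. We may assume $e^\theta\ge C_0$, as otherwise $G$ is empty.

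Fix $z$ and normalize $\max_B|\psi|=1$. Call $y$ \emph{large} if $|\psi(y)|\ge e^{-4\theta(y_1+1)}$. We have to find a large site in $B'$. We expose the potential layer by layer. A run is abandoned, and is not counted as a failure, as soon as the exposed layers show that $G$ does not hold. A large site is \emph{current} if it is selected when just the layers below it have been exposed.

If $y$ is large then, on $G$, the equation at $y+e_1$ shows that one of $y+e_1$, $y+2e_1$, $y+e_1\pm e_j$ ($j\ge2$) is large. By iteration, for $k\ge y_1$,
\begin{equation}\label{cone}
\text{layer $k$ or layer $k+1$ contains a large site $w$ with $|w'-y'|\le k-y_1$.}
\end{equation}
We search layer $k$ first, so that the site found is current. In particular we can start from a current site in layer $0$ or $1$ with $|y'|\le b+1$.

We claim that if $y$ is current, $x_1-y_1=l$ and $|x'-y'|\le l/2$, then
\begin{equation}\label{aim}
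\text{$x$ fails to be large with conditional probability at most $Cl^{-1/4}$.}
\end{equation}
Let $m=\lfloor\sqrt l/3\rfloor$ and consider the sites $y+me_1+ie_2$, $0\le i<m$. Fix all potentials except $q_y$. By (\ref{aff}), two values of $q_y$ at which the same one of these sites is not large differ by at most $2e^{-3\theta}\le s_0$. Hence fewer than $m/2$ of the sites are large with probability at most $\rho$. If this happens, pass by (\ref{cone}) to a current site in layer $y_1+m$ or $y_1+m+1$ and try again. Except with probability $\rho^m$ we reach a layer $k\le y_1+m(m+1)$, not yet exposed, with at least $m/2$ large sites $w$ satisfying $|w'-y'|\le m(m+1)$. For large $l$ all of them satisfy $w\prec x$. Now condition on all layers except the $k$-th. By (\ref{aff}), $\psi(x)$ is affine in the potentials of this layer, with at least $m/2$ coefficients of modulus $\ge e^{-\theta-4\theta(k+1)}$. Theorem \ref{LO} gives (\ref{aim}). Case (i) follows.

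In case (ii) fix an even $l$ for which the bound in (\ref{aim}) is at most $1/10$. From a current site $y$, aim at a site $x$ in layer $y_1+l$ with $|x'|=(|y'|-l/2)_+$ and $|x'-y'|\le l/2$. If $x$ is large, make it current; otherwise use (\ref{cone}) with $k=y_1+l$. Let $Z_i$ be the value of $e^{|y'|/l}$ after $i$ moves, with $Z_i=0$ if the run has been abandoned or has passed layer $20b$. Then
\[
\E Z_{i+1}\le(e^{-1/2}+e/10)\,\E Z_i+1\le0.9\,\E Z_i+1 ,
\]
so $\E Z_i\le11$ for $i\ge10(b+1)/l$. The last current site below layer $20b$ has its index $i$ between $10(b+1)/l$ and $20b$. Except with probability $Cbe^{-b/(2l)}$ it therefore has $|y'|\le b/2$, and then (\ref{cone}) produces a large site in $B'$. \qed

We now return to the torus and treat all solutions simultaneously. Let $I\subset\Lambda$ be non-random, $|I|\le W$, and let $L/\lambda\le t\le N$. Put
\[
\mathcal S=\{\psi\in\C^\Lambda:\ |\psi|\le e^t\text{ on }\Lambda,\ \ |M\psi|\le1\text{ off }I\}.
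\]
For $\psi\in\mathcal S$ write $h=\log^+|\psi|$ and $h_B(x)=\max_{x+B}h$.

\begin{Lemma}\label{all}
In both cases (i) and (ii), if $D\le\sqrt L$ then
\[
\E\sup_{\psi\in\mathcal S}\ \av_x\,\big(h_B(x)-h_{B'}(x)\big)_+\le C\eta t+(D\lambda)^C\,t/L .
\]
\end{Lemma}

\pf Number the layers $0,\dots,L-1$ and introduce coordinates $u=T\psi$ as follows: $u_x=e^{-t}\psi(x)$ if $x_1\in\{0,1\}$ or $x-e_1\in I$, and $u_x=(M\psi)(x-e_1)$ otherwise. The matrix $T$ is triangular, with diagonal entries $e^{-t}$ or $-\chi_1e^{g_1}$. Write $\psi(y)=f_yu$, where $f_y$ is a row of $T^{-1}$. By Hadamard's inequality,
\begin{equation}\label{vol}
\det\Big(1+\sum_yf_y^*f_y\Big)=\frac{\det(1+TT^*)}{|\det T|^2}\le e^\Theta,\qquad\Theta=2\Xi+CN+6tW .
\end{equation}

Let $\mathcal C_x=x+[0,D]\times[-3D,3D]^{d-1}$. Discard the $x$ for which $\mathcal C_x$ meets $I$ or one of the layers $0$, $L-1$; there are at most $D^CW$ of them. Divide the remaining $x$ into at most $CD^d$ classes, so that the boxes in each class are disjoint. Let $x^1,\dots,x^m$ be one class, in order of non-decreasing first coordinate. Fix $\Gamma\in[d\lambda,t]$.

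A \emph{list} $\cL$ is a set of pairs $(y,k)$ with $y\in\bigcup_i(x^i+B')$ and $k\in\{0,\dots,N\}$. Given a list, put
\[
A_i=1+\sum e^{-2k}f_y^*f_y,\qquad\|f\|_i=\sup\{|fu|:u^*A_iu\le1\},
\]
where the sum is over the pairs of $\cL$ with $y\in\bigcup_{j<i}(x^j+B')$. Call $i$ \emph{unlucky} if
\[
\max_{y\in x^i+B'}\|f_y\|_i<e^{-\Gamma}\max_{y\in x^i+B}\|f_y\|_i .
\]
Fix the list, and condition on $z$, on the layers below $x^i$ and on the boxes $\mathcal C_{x^j}$, $j<i$. This determines $A_i$ and the $f_y$, $y\in x^i+B$, and reveals nothing about the potential in $\mathcal C_{x^i}$. Moreover, neither $A_i-1$ nor these $f_y$ involve the coordinates $u_{w+e_1}$, $w\in\mathcal C_{x^i}$. So the maximum on the right is attained at a vector $u$ which is determined by the conditioning and vanishes in these coordinates. Thus $T^{-1}u$ solves the homogeneous equation in $\mathcal C_{x^i}$ with known initial values, and $i$ is unlucky with conditional probability at most $\eta(z,\Gamma)$.

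The number $X_\cL$ of unlucky indices therefore satisfies $\E(e^{X_\cL}\mid z)\le e^{2m\eta(z,\Gamma)}$. There are at most $N^3$ pairs $(y,k)$, so $\sum_\cL N^{-3|\cL|}\le e$. By Jensen's inequality,
\begin{equation}\label{lists}
\E\max_\cL\big(X_\cL-3|\cL|\log N\big)\le2m\,\E\eta(z,\Gamma)+1 .
\end{equation}

Given $\psi\in\mathcal S$, we build a list by going through $i=1,\dots,m$. If some $y\in x^i+B'$ has $\|f_y\|_i>e^{h(y)+\Gamma}$, we call $i$ a \emph{mistake} and add one such pair $(y,\lceil h(y)\rceil)$. A mistake multiplies $\det A_i$ by $1+e^{-2k}\|f_y\|_i^2\ge e^\Gamma$. Hence $|\cL|\le\Theta/\Gamma$ by (\ref{vol}). Also $u=T\psi$ satisfies $u^*A_iu\le2N$, so $|\psi(y)|\le e^\Gamma\|f_y\|_i$ for all $y$. Consequently $h_B(x^i)\le h_{B'}(x^i)+3\Gamma$ unless $i$ is unlucky or a mistake. Summing (\ref{lists}) over the classes and using Lemma \ref{one}, we get
\[
\E\sup_{\psi\in\mathcal S}\#\{x:h_B(x)-h_{B'}(x)>3\Gamma\}\le2\eta N+(D\lambda)^C\,(N+tW)/\Gamma .
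\]
It remains to integrate over $\Gamma\in[d\lambda,t]$ and to note that $1\le\lambda t/L$. \qed

\begin{Prop}\label{uc}
Let $I$ and $t$ be as above and $\ell\ge1$. For an $N\times N$ matrix $X$ put $h(x)=\log^+\|X^*\delta_x\|$. Then
\[
\E\sup_X\ \max_{|a|\le\ell}\ \av_x|h(x+a)-h(x)|\le t\,\big(\lambda^C\ell/L+L^{-c}\big),
\]
the supremum being over all $X$ with $\|X\|\le e^t$ and $\|1_{I^c}MX\|\le1$.
\end{Prop}

\pf A random unit vector $v$ satisfies, with positive probability, $|(Xv)(x)|\ge N^{-2}\|X^*\delta_x\|$ for all $x$. As $Xv\in\mathcal S$, it suffices, at the cost of an error $C\lambda$, to consider $h=\log^+|\psi|$ with $\psi\in\mathcal S$. The bounds below refer to the expectation of the supremum over $\psi$.

Take $b=\lceil\lambda^2\rceil$. In case (ii), $h_{B'}$ is a translate of $h_B$, so $\av|h_B-h_{B'}|=2\av(h_B-h_{B'})_+\le\lambda^Ct/L$. Comparing the choices $a=0$ and $a=e_j$ gives $\av|h_B(x+e_j)-h_B(x)|\le\lambda^Ct/L$, and hence the required bound for $h_B$. Next use case (i) with $D$ a small power of $L$. Since $h\le h_B$,
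\[
\av|h_B-h|=\av_x\big(h_B(x)-h(x+De_1)\big)\le tL^{-c}.
\]
The triangle inequality completes the proof. \qed

\section{Supports of approximate solutions}\label{s4}

Proposition \ref{uc} still permits an approximate solution to be negligible on a large region. Here we exclude this.

A \emph{diagonal} is a line $\{x+l(e_1-e_2):l\in\Z\}$. Let $F_p=\{x\in\Z^d:\text{all }x_j\ge0,\ |x|=p\}$. Every finite subset of a diagonal lies in a translate of some $F_p$.

\begin{Lemma}\label{minor}
Let $b\in\Z^d$, $p\le b_j<L/2$, $F=F_p$, $T=b-F$, and $\prod_j[0,b_j]\subset X\subset\Lambda$. For every potential, the minor of $M$ with rows $X\setminus T$ and columns $X\setminus F$ is a polynomial in $z$ whose leading coefficient has modulus at least $e^{-CL|F|}$. The same holds with $F$ and $T$ interchanged.
\end{Lemma}

\pf Let $J_X$ be the restriction of $J_L$ to $X$. By Jacobi's identity the minor is
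\[
\pm\det(J_X-z)\,\det\big[(J_X-z)^{-1}_{xy}\big]_{x\in F,\,y\in T}.
\]
A walk on the torus from $x\in F$ to $y\in T$ has length at least $m=|b|-2p$, with equality only if all its steps are among $e_1,\dots,e_d$. Such walks stay in $X$. Let $P_{xy}$ be their number. As $z\to\infty$,
\[
(J_X-z)^{-1}_{xy}=-z^{-m-1}P_{xy}\prod_j(-\chi_je^{g_j})^{y_j-x_j}+O(z^{-m-2}).
\]
The integer matrix $P$ is the matrix of the bijection in Theorem \ref{HL}, in the monomial bases. Hence $|\det P|\ge1$. For the last assertion consider $M^T$. \qed

Let $I,S\subset\Lambda$ be non-random and $L/\lambda\le t\le N$. A subspace $\cE\subset\C^\Lambda$ is \emph{$(I,t)$-null} if $\|1_{I^c}M\psi\|\le e^{-t}\|\psi\|$ on $\cE$. Let $n(I,S,t)$ be the largest dimension of such a subspace consisting of vectors that vanish on $S$. With $\vartheta=(1-\rho)/4$, define
\begin{gather*}
\alpha_x=\sup\{|\psi(x)|^2:\ \psi|_S=0,\ e^{-2t}\|\psi\|^2+\|1_{I^c}M\psi\|^2\le1\},\\
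\Phi=\Phi(I,S,t)=\{x:\alpha_x>e^{(2-\vartheta)t}\}.
\end{gather*}
A unit vector $\psi$ in a subspace counted by $n(I,S,t)$ satisfies
\begin{equation}\label{off}
|\psi(x)|^2\le2e^{-\vartheta t}\qquad\text{for }x\notin\Phi .
\end{equation}
The next lemma says that for typical $z$ a small set $\Phi$ cannot carry many such vectors.

\begin{Lemma}\label{thin}
(a) If $I=\emptyset$, then $t\,n(I,S,t)\le C\lambda|\Phi|$ with probability at least $1-CN^{-2}$.

(b) If $I$ is a fixed finite subset of a diagonal and $t=\varepsilon N$ with $\varepsilon$ fixed, then, uniformly in $S$,
\[
\Pp\big(n(I,S,t)\ge1,\ |\Phi|\le N\lambda^{-4}\big)\to0 .
\]
\end{Lemma}

\pf Fix $q$ and $\operatorname{Im}z$. For $x\notin S$ we have $\alpha_x=(e^{-2t}+A^*A)^{-1}_{xx}$, where $A$ is $M$ with the rows $I$ and the columns $S$ deleted. This is a ratio of real polynomials in $\operatorname{Re}z$ of degree at most $2N$. So $\Phi$ takes at most $CN^2$ values as $\operatorname{Re}z$ varies. Suppose that a non-zero polynomial of degree at most $N$ is assigned to each value. Outside a set of $\operatorname{Re}z$ of length $CN^{-2}$, the point $z$ is at distance at least $N^{-5}$ from all roots of all these polynomials. We assume this below.

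(a) Use the polynomial $\det(J_\Phi-z)$. By Gershgorin's theorem its roots can be labelled $\zeta_x$, $x\in\Phi$, so that $|\zeta_x-q_x|\le CN$. Then $e^{\kappa_x}\le|\zeta_x-z|+CN\le N^7|\zeta_x-z|$, and
\[
\log|\det(J_\Phi-z)|\ge\sum_{x\in\Phi}\kappa_x-7|\Phi|\log N .
\]
On the other hand, the off-diagonal part of $M$ is bounded, so (\ref{off}) shows that $J_\Phi-z$ has at least $n(I,S,t)$ singular values below $e^{-\vartheta t/3}$. Now apply (\ref{had}).

(b) After a translation, $I\subset F=F_p$ with $p$ fixed. Suppose that $|\Phi|\le N\lambda^{-4}$, and let $\ell=\lfloor L\lambda^{-3/d}\rfloor$. By counting, there is $b\in[p,\ell]^d$ for which $T=b-F$ misses $\Phi$. Take the first such $b$, put $X=\Phi\cup[0,\ell]^d$, and use the minor with rows $X\setminus F$ and columns $X\setminus T$. By Lemma \ref{minor} its modulus is at least $e^{-CL|F|-C\lambda|X|}=e^{-o(N)}$.

Since $\kappa_0$ is integrable, the maximum of $\sum_{x\in X}\kappa_x$ over all $X$ with $|X|\le3N\lambda^{-3}$ is $o(N)$ in probability. If $n(I,S,t)\ge1$, restrict a vector satisfying (\ref{off}) to $X\setminus T$. This shows that our submatrix has a singular value below $e^{-\vartheta t/3}$. By (\ref{had}) the minor is then at most $e^{-\vartheta\varepsilon N/3+o(N)}$, a contradiction. \qed

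Let $\Sigma_p=\{x\in\Z^d:|x|=p\}$ be the union of the $2^d$ reflections of $F_p$.

\begin{Lemma}\label{sphere}
If $S$ is a translate of $\Sigma_p$, $1\le p<L/4$, then
\[
\E|\Phi(I,S,t)|\le CN\Big(\frac{|I|+N/t}{|F_p|}+\frac pL\Big).
\]
\end{Lemma}

\pf We may take $S=\Sigma_p$. Let $F=F_p$, let $A$ be $M$ with the columns $F$ deleted, and let $\Pi$ be the projection onto $\ker A^*=\{\phi:M^*\phi=0\text{ off }F\}$. Let $T=b-F$ be as in Lemma \ref{minor}, and $A_{T^c}$ be $A$ with the rows $T$ deleted. Almost surely $\Pi=1-A(A^*A)^{-1}A^*$, which gives
\[
\det\Pi_{TT}=|\det A_{T^c}|^2/\det(A^*A).
\]
Hence $\E\log(1/\det\Pi_{TT})\le CN$, by Lemma \ref{minor}, (\ref{pol}) and $\det(A^*A)\le e^{2\Xi}$.

Put $\cE=\{\phi\in\ker A^*:\phi|_I=0\}$, and call $x$ \emph{dark} if $\|\Pi_\cE\delta_x\|\le e^{-t/2}$. The rank of $\Pi-\Pi_\cE$ is at most $|I|$. So if $j$ sites of $T$ are dark, at least $j-|I|$ eigenvalues of $\Pi_{TT}$ are at most $Ne^{-t}$, and the others are at most $1$. Thus $\E j\le|I|+CN/t$. Every site of $[p,L/2-p)^d$ lies in $|F|$ of the sets $T$. The expected number of dark sites in this cube is therefore at most $N(|I|+CN/t)/|F|$.

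Now resample $q_x$. If $\phi\in\cE$ is a unit vector and $\psi|_S=0$, then (\ref{flip}) gives $|s\phi(x)\psi(x)|\le\|1_{I^c}\tilde M\psi\|$. So if $x$ is not dark and $|s|>s_0$, then $\tilde\alpha_x\le s_0^{-2}e^t$ and $x\notin\tilde\Phi$. It follows that
\[
(1-\rho)\,\Pp(x\in\Phi)\le\Pp(x\text{ is dark}).
\]
The same argument applies to the reflections of $F$. The reflected cubes cover all but $CNp/L$ sites. \qed

For a subspace $\cE$ and $\tau>0$ let $Z(\cE)=\{x:\|\Pi_\cE\delta_x\|\le e^{-4\tau}\}$. Denote by $\zeta(I,r,\tau)$ the maximum of $|Z(\cE)|/N$ over the $(I,10\tau)$-null subspaces of dimension at least $r$, with $\zeta=0$ if there are none.

\begin{Prop}\label{full}
(a) There is a constant $K_1$ such that $\E\zeta(\emptyset,r,\tau)\le C\lambda^{-2}$ whenever
\[
L\lambda^{K_1}\le\tau\le N\lambda^{-2}\qquad\text{and}\qquad r=\lceil N/(\tau\lambda^2)\rceil .
\]

(b) If $I$ is a fixed finite subset of a diagonal and $0<\varepsilon\le1/10$, then $\E\zeta(I,1,\varepsilon N)\to0$.
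\end{Prop}

\pf We treat both parts together, with $r=1$ and $\tau=\varepsilon N$ in (b). Let $p$ be the least integer with $|F_p|\ge r\lambda^8$. By the choice of $K_1$ we can make $p/L$ smaller than any given power of $1/\lambda$. For $S=x+\Sigma_p$, Lemma \ref{sphere} gives $\E|\Phi(I,S,\tau)|\le CN\lambda^{-6}$. So $|\Phi|\le N\lambda^{-4}$ except with probability $C\lambda^{-2}$. By Lemma \ref{thin}, the event
\begin{equation}\label{ev}
n(I,x+\Sigma_p,\tau)\ge r/2
\end{equation}
has probability at most $C\lambda^{-2}$ in part (a) and $o(1)$ in part (b), uniformly in $x$.

Let $\cE$ be $(I,10\tau)$-null, $\dim\cE\ge r$, and let $h(x)=\log^+(e^{10\tau}\|\Pi_\cE\delta_x\|)$. Thus $h\le6\tau$ on $Z(\cE)$. Call $y$ exceptional if $h(y)>7\tau$ or $\kappa_y>\tau$. Suppose that $x+\Sigma_p$ contains at most $r/2$ exceptional sites. The vectors of $\cE$ vanishing at these sites form a space of dimension at least $r/2$. Setting such a vector $\psi$ to zero on the rest of $x+\Sigma_p$ changes $\psi$ and $M\psi$ by at most $Ne^{-2\tau}\|\psi\|$. Hence (\ref{ev}) holds.

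Therefore the number of $x\in Z(\cE)$ for which (\ref{ev}) fails, divided by $N$, is at most
\[
\frac{2|\Sigma_p|}r\Big(\frac1\tau\max_{|a|\le p}\av_x|h(x+a)-h(x)|+\av_y1_{\{\kappa_y>\tau\}}\Big).
\]
By Proposition \ref{uc} with $X=e^{10\tau}\Pi_\cE$, the supremum of this over $\cE$ has expectation at most $C\lambda^8(\lambda^Cp/L+L^{-c}+1/\tau)$. This is at most $\lambda^{-2}$ if $K_1$ is large. \qed

\section{The number of small singular values}\label{s5}

We begin with part (b) of Theorem \ref{th2}. Let $\tau$ and $r$ be as in Proposition \ref{full}(a). Let $\cE_1$ and $\cE_2$ be the spans of the left and of the right singular vectors of $M$ with $\sigma_j\le e^{-10\tau}$. Resample $q_x$. If $\dim\tilde\cE_2\ge r+1$ then $\dim\cE_1\ge r$, since $\tilde M-M$ has rank at most one. By (\ref{flip}),
\[
|s|\,\|\Pi_{\cE_1}\delta_x\|\,\|\Pi_{\tilde\cE_2}\delta_x\|\le2e^{-10\tau},
\]
so $|s|>s_0$ implies $x\in Z(\cE_1)\cup Z(\tilde\cE_2)$. Hence
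\[
(1-\rho)\,\Pp\big(n(10\tau)>r\big)\le\sum_{i=1,2}\Pp\big(\dim\cE_i\ge r,\ x\in Z(\cE_i)\big).
\]
By Proposition \ref{full}(a) for $M^*$ and $M$, the average of the right side over $x$ is at most $C\lambda^{-2}$. We apply this to the $O(\lambda)$ numbers $\tau=2^{-i}N\lambda^{-2}\ge L\lambda^{K_1}$, $i\ge0$. Since $n(t)$ is non-increasing, part (b) follows with $K_0=K_1+1$.

The same reasoning gives a fact needed in the next section. Call a pair $(I,S)$ of finite subsets of $\Z^d$ \emph{admissible} if each of them lies in a diagonal and $|S|>|I|$.

\begin{Corol}\label{tall}
For every admissible pair and every $\varepsilon>0$, $\Pp(n(I,S,\varepsilon N)\ge1)\to0$.
\end{Corol}

\pf We may assume $\varepsilon\le1$. Repeat the argument with $10\tau=\varepsilon N$. Take
\[
\cE_1=\{\phi:M^*\phi=0\text{ off }S,\ \phi|_I=0\},
\]
which is always non-zero. Let $\cE_2$ be spanned by the right singular vectors, with singular values at most $e^{-10\tau}$, of $M$ with the rows $I$ and the columns $S$ deleted. Then use Proposition \ref{full}(b) for $(M^*,S)$ and for $(M,I)$. \qed

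We turn to part (a). Fix $K>0$; constants may now depend on it. Let $t=L/\lambda$, and for $S\subset\Lambda$ put
\[
Q_S=e^{-2t}+1_S+M^*M,\qquad h_x^S=\log\big(1+(Q_S^{-1})_{xx}\big).
\]
Then $0\le h_x^S\le2t+1$, $h^S_x$ decreases as $S$ grows, and
\begin{equation}\label{pin}
\log\det Q_{S\cup x}-\log\det Q_S=h_x^S\qquad(x\notin S).
\end{equation}
Proposition \ref{uc} with $X=Q_S^{-1/2}$ applies to $h^S/2$, up to a bounded error.

\begin{Lemma}\label{mean}
$\E(h_x^\emptyset\mid z)\le(2-4\vartheta)t+C$.
\end{Lemma}

\pf Let $\hat h_x$ be defined as $h_x^\emptyset$ is, but for $M^*$ or, equivalently, for $M^T$. The map $y\mapsto2x-y$ turns $M^T$ into $M$ with a reflected potential. So $\hat h_x$ and $h_x^\emptyset$ have the same law given $z$. If $\|\psi\|,\|\phi\|\le e^t$ and $\|\tilde M\psi\|,\|M^*\phi\|\le1$, then (\ref{flip}) gives $|s\phi(x)\psi(x)|\le2e^t$. Hence $\tilde h_x^\emptyset+\hat h_x\le2t+C$ when $|s|>s_0$. The sum is always at most $4t+2$, so its mean is at most $(2+2\rho)t+C$. \qed

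To pass from the mean to typical values we add random pins. Let $\theta=\lambda^{-K-3}$ and $p_0=\theta/L$. Let $V$ be a cube of side $\lfloor L\lambda^{-K_2}\rfloor$ containing $0$, where $K_2$ is a large constant. Take $\xi_x$ uniform on $[0,1]$ and $p$ uniform on $[0,p_0]$, independent of each other and of $(q,z)$, and put
\begin{gather*}
S_0=\{x:\xi_x\le p\},\qquad S_1=S_0\cup\{x\in V:\xi_x\le p+p_0\},\qquad S_2=\{x:\xi_x\le2p_0\},\\
Y=\log\det Q_{S_1}-\log\det Q_{S_0},\qquad\bar Y=\E(Y\mid q,z),\qquad\bar h_x=\E(h_x^{S_2}\mid q,z).
\end{gather*}
Add the points of $S_1\setminus S_0$ one at a time. By (\ref{pin}), a point $x$ contributes to $Y$ an amount between $h_x^{S_2\setminus x}$ and $h_x^\emptyset$. Therefore
\begin{equation}\label{sand}
p_0\sum_{x\in V}\bar h_x\le\bar Y\le p_0\sum_{x\in V}h_x^\emptyset .
\end{equation}

\begin{Lemma}\label{var}
$\E\big(\bar Y-\E(\bar Y\mid z)\big)^2\le Nt^2L^{-c}$.
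\end{Lemma}

\pf Resample $q_x$. The product $(Q_S^{-1})_{xx}\det Q_S$ is a principal minor of $Q_S$ that does not contain $q_x$. Since $Q_{S_0}\le Q_{S_1}\le(1+e^{2t})Q_{S_0}$, this implies $|Y-\tilde Y|\le3t$. By the Efron--Stein inequality it is thus enough to show that, for $S=S_0$ and $S=S_1$,
\begin{equation}\label{infl}
\av_x\E|\log\det Q_S-\log\det\tilde Q_S|\le tL^{-c}.
\end{equation}
Each of the matrices $Q_{S\cup x}$, $\tilde Q_{S\cup x}$ is at most $(1+|s|)^2$ times the other. So resampling changes every $h_y^{S\cup x}$ by at most $2\log(1+|s|)$. By the remark about the minor, the same is true of $\log\det Q_{S\cup x}$. With (\ref{pin}) and the triangle inequality we obtain, for any $y$,
\[
\E|\log\det Q_S-\log\det\tilde Q_S|\le C+2\E|h_x^S-h_y^S|+2\E(h_y^S-h_y^{S\cup x}).
\]
Average this over $x$ and $y=x+a$, $|a|\le L^{3/4}$. The middle term gives at most $tL^{-c}$ by Proposition \ref{uc}. For the last term, Russo's formula reads
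\[
-\frac d{dp}\,\E(h_y^S\mid p)=\sum_x\E\big(h_y^{S\setminus x}-h_y^{S\cup x}\mid p\big).
\]
Integration in $p$ gives $\sum_x\E(h_y^S-h_y^{S\cup x})\le3t/p_0$. So the last term contributes at most $Ct/(p_0L^{3d/4})\le tL^{-1/3}$. This proves (\ref{infl}). \qed

Since $d\ge2$, we have $(p_0|V|)^2\ge W^2\lambda^{-C}\ge N\lambda^{-C}$. Lemmas \ref{mean} and \ref{var}, (\ref{sand}) and Chebyshev's inequality show that
\[
\av_{x\in V}\bar h_x\le(2-3\vartheta)t\qquad\text{with probability at least }1-L^{-c}.
\]
If $K_2$ is large, Proposition \ref{uc} and translation invariance give $\E|\bar h_0-\av_{V}\bar h|\le\theta t$. Hence $\bar h_0\le(2-2\vartheta)t$ except with probability $C\theta$. On this event Markov's inequality yields
\[
\Pp\big(h_0^{S_2}>(2-\vartheta)t\mid q,z\big)\le1-\vartheta/2 .
\]

Let $S$ be the union of $\lceil\lambda\rceil$ independent copies of $S_2$. If $0\in\Phi(\emptyset,S,t)$, then $h_0^{S_2}>(2-\vartheta)t$ for each copy. So $\E|\Phi(\emptyset,S,t)|\le C\theta N$, while $\E|S|\le C\lambda\theta W$. By Lemma \ref{thin}(a), applied conditionally on $S$,
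\[
n(t)\le|S|+n(\emptyset,S,t)\le|S|+C\lambda|\Phi(\emptyset,S,t)|/t
\]
with probability tending to one. The right side has expectation at most $C\lambda^2\theta W=CW\lambda^{-K-1}$. This proves part (a) of Theorem \ref{th2}.

\section{The smallest singular value}\label{s6}

It remains to prove part (c). Let $\cA_L$ be the event $\sigma_1\le e^{-\varepsilon N}$, and suppose that $\Pp(\cA_L)\ge\gamma>0$ along a sequence of $L$. From now on $L$ runs through this sequence or a subsequence. We shall see that many changes of the potential at two sites preserve $\cA_L$. This forces a quadratic expression in four solutions to vanish on a set of positive density, which will prove to be impossible.

Choose a Borel set $O$ with $0<\Pp(q_0\in O)<1$. We can write $q_x=q_x^{\omega_x}$, where $q_x^1$ and $q_x^0$ have the laws of $q_0$ conditioned on $O$ and on its complement, $\omega_x\in\{0,1\}$ is a biased coin, and all these variables are independent. Thus $q_x^0\ne q_x^1$. We use $\omega$ also for the whole outcome, and $\omega^i$, $\omega^{ij}$ for the outcomes obtained by turning over the coin at $i$, or the coins at $i$ and $j$. Turning over a coin changes probabilities by a bounded factor. A \emph{segment} is a finite set of consecutive sites of a diagonal.

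\begin{Lemma}\label{pairs}
Let $X$ be a finite disjoint union of segments of the same length $\ell\ge2/\beta$, and let $\cA$ be any event. Outside an event of probability $C\beta$, every $\omega\in\cA$ has the following property. There are $i\ne i'$ in one of the segments and a set $\cJ\subset X\setminus\{i,i'\}$, $|\cJ|\ge\beta^2|X|/2$, such that $\omega^{ij},\omega^{i'j}\in\cA$ for all $j\in\cJ$.
\end{Lemma}

\pf Let $\cA'$ be the set of $\omega\in\cA$ for which fewer than $\beta|X|^2$ ordered pairs $i\ne j$ in $X$ have $\omega^{ij}\in\cA$. Put $f(\omega)=\av_{i\in X}1_{\cA'}(\omega^i)$. Then
\[
c\,\Pp(\cA')^2\le(\E f)^2\le\E f^2\le C(\beta+1/|X|)\,\Pp(\cA'),
\]
so $\Pp(\cA')\le C\beta$. For $\omega\in\cA\setminus\cA'$ there is a segment for which the numbers $m_j$ of its sites $i\ne j$ with $\omega^{ij}\in\cA$ satisfy $\av_{j\in X}m_j\ge\beta\ell$. Then $\av_jm_j(m_j-1)\ge\beta^2\ell^2/2$, and some pair $i,i'$ of this segment is as required. \qed

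By Corollary \ref{tall} and a diagonal argument we can pass to a subsequence and choose $\tau_L\to\infty$, $\tau_L=o(N)$, so that the following holds almost surely. For every admissible pair $(I,S)$, the matrices obtained from $M$ and $M^T$ by deleting the rows $I$ and the columns $S$ have least singular value at least $e^{-o(\tau_L)}$. Call an outcome \emph{typical} if this holds for it and for all outcomes differing from it in finitely many coins. Almost every outcome is typical.

We now turn approximate identities into exact ones. Fix a typical outcome, a free ultrafilter on an infinite set of values of $L$, and a \emph{scale} $T_L$, equal to $\tau_L$ or to $N$. Call a sequence of complex numbers $a_L$ \emph{moderate} if the limit of $T_L^{-1}\log|a_L|$ along the ultrafilter is $\le0$, and \emph{negligible} if it is $<0$. The moderate sequences modulo the negligible ones form a field $\K\supset\C$.

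Consider sequences of vectors $\psi_L$ such that $\|\psi_L\|$ is moderate and $\|1_{X^c}M\psi_L\|$ is negligible for some fixed finite set $X$. Taking their values site by site we obtain a $\K$-linear space $\mathcal V$ of functions $\Z^d\to\K$. Define $\hat{\mathcal V}$ in the same way using $M^T$. These spaces do not change when finitely many coins are turned over. On them $M$ and $M^T$ act as difference operators and produce finitely supported functions. We have:
\begin{itemize}
\item[(P1)] $\sum_x\phi(x)(M\psi)(x)=\sum_x\psi(x)(M^T\phi)(x)$ for $\psi\in\mathcal V$, $\phi\in\hat{\mathcal V}$.
\item[(P2)] If $(I,S)$ is admissible, $\psi\in\mathcal V$, $M\psi=0$ off $I$ and $\psi|_S=0$, then $\|\psi_L\|$ is negligible, and so $\psi=0$. The same holds for $\hat{\mathcal V}$ and $M^T$.
\end{itemize}
Indeed, (P1) is inherited from the torus, and (P2) follows by applying the bound on the least singular value to $1_{S^c}\psi_L$.

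Suppose that $\omega\in\cA_L$ for all $L$ under consideration. Unit vectors with
\begin{equation}\label{null}
\|M\psi_L\|\le e^{-\varepsilon N},\qquad\|M^T\phi_L\|\le e^{-\varepsilon N}
\end{equation}
then give $\psi\in\mathcal V$ and $\phi\in\hat{\mathcal V}$ with $M\psi=0=M^T\phi$. By (P2) with $I=\emptyset$ and $|S|=1$, these functions vanish nowhere and span the two kernels.

The functions $e^{g\cdot x}\psi(x)$ and $e^{-g\cdot x}\phi(x)$ solve one and the same equation, the one with $g=0$. The case when they are locally proportional needs separate treatment. For a segment $D$ let $\cA_L(D)$ be the event that there are unit vectors satisfying (\ref{null}) and
\[
\big|e^{g\cdot(x-y)}\psi_L(x)\phi_L(y)-e^{g\cdot(y-x)}\psi_L(y)\phi_L(x)\big|\le e^{-\tau_L}\qquad\text{for all }x,y\in D .
\]

\begin{Lemma}\label{alg}
Let $\omega$ be typical, let $i\ne i'$ lie on a diagonal, and let $\cJ$ be a non-empty finite set not containing $i,i'$. Suppose that $\omega$, $\omega^{ij}$, $\omega^{i'j}$ ($j\in\cJ$) belong to $\cA_L$ for all $L$ in an infinite set.

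(a) At either scale there are $u\in\mathcal V$ and $\hat u\in\hat{\mathcal V}$, with $Mu=M^T\hat u=0$ off $\{i,i'\}$, such that $u\phi+\psi\hat u=0$ on $\cJ$, and $u/\psi$ takes no value three times on any diagonal.

(b) If $i$, $i'$ and $\cJ$ lie in a segment $D$ and all these outcomes belong to $\cA_L(D)$, then $|\cJ|\le2$.
\end{Lemma}

\pf Throughout, $M$ refers to $\omega$. Let $s_x\ne0$ be the change of $q_x$ caused by turning over its coin, and put $a_x=1/(s_x\psi(x)\phi(x))$. Let $\psi^{ij}$, $\phi^{ij}$ be the null functions of the outcome $\omega^{ij}$. Then
\[
M\psi^{ij}=-s_i\psi^{ij}(i)\delta_i-s_j\psi^{ij}(j)\delta_j\ne0,
\]
and by (P1) the pairing of this function with $\phi$ is zero. The analogous statement holds for $\phi^{ij}$. So we may normalize
\[
M\psi^{ij}=\frac{\delta_i}{\phi(i)}-\frac{\delta_j}{\phi(j)},\qquad
M^T\phi^{ij}=\frac{\delta_i}{\psi(i)}-\frac{\delta_j}{\psi(j)} .
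\]
Both $f^{ij}=\psi^{ij}/\psi$ and $\hat f^{ij}=\phi^{ij}/\phi$ then equal $-a_i$ at $i$ and $a_j$ at $j$. Do the same for $i'$. Property (P1) for $\psi^{ij}$ and $\phi^{i'j}$ gives $\hat f^{i'j}(i)=f^{ij}(i')$. Hence $v_j=f^{ij}-f^{i'j}$ and $\hat v_j=\hat f^{ij}-\hat f^{i'j}$ satisfy
\[
v_j(j)=\hat v_j(j)=0,\qquad v_j(i')+\hat v_j(i)=a_{i'}-a_i .
\]
Fix $j_0\in\cJ$ and put $v=v_{j_0}$, $\hat v=\hat v_{j_0}$. The function $M(v_j\psi)=\delta_i/\phi(i)-\delta_{i'}/\phi(i')$ does not depend on $j$, so $v_j-v$ is a constant. Likewise $\hat v_j-\hat v$ is a constant. The second identity shows that the two constants are opposite, and the first then gives $v+\hat v=0$ on $\cJ$. Take $u=v\psi$ and $\hat u=\hat v\phi$. For $a\in\K$ the function $u-a\psi$ is non-zero, so by (P2) it has at most two zeros on a diagonal. This proves (a).

For (b) use the scale $\tau_L$. On $D$, both $\phi/\psi$ and $\phi^{ij}/\psi^{ij}$ are multiples of $e^{2g\cdot x}$. So $f^{ij}$ and $\hat f^{ij}$ are proportional on $D$. They agree at $j$, hence they coincide on $D$. The same holds for $i'$, and therefore $v=\hat v$ on $D$. Thus $v=0$ on $\cJ$, and $|\cJ|\le2$ by (a). \qed

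It follows that for a segment $D$ of length $m$
\begin{equation}\label{deg}
\limsup_L\,\Pp(\cA_L(D))\le Cm^{-1/2}.
\end{equation}
To see this, apply Lemma \ref{pairs} to $\cA_L(D)$ with $X=D$ and $\beta=3/\sqrt m$. If the upper limit exceeded $C\beta$, then by Fatou's lemma some typical outcome would lie in $\cA_L(D)$ and have the property in Lemma \ref{pairs} for infinitely many $L$. We could take $i,i',\cJ$ to be the same for infinitely many of these $L$. As $|\cJ|>2$, this would contradict Lemma \ref{alg}(b).

The last ingredient is a quadratic counterpart of Lemma \ref{all}. For integers $\ell,m'$ put
\begin{gather*}
X_\ell=\{l_1(e_1-e_2)+l_2e_2+\dots+l_de_d:\ 0\le l_1,\dots,l_d<\ell\},\\
D(j)=\{j-3m'e_1+l(e_1-e_2):\ 0\le l<m'\}.
\end{gather*}
Every $y\in D(j)$ satisfies $y\prec j$, and no two sites of $D(j)$ are related by $\prec$. Given four functions $\Psi_1,\dots,\Psi_4$ on $\Z^d$, set
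\[
\mathcal Q(y,w)=\Psi_1(y)\Psi_2(w)+\Psi_1(w)\Psi_2(y)+\Psi_3(y)\Psi_4(w)+\Psi_3(w)\Psi_4(y).
\]
Call $j$ \emph{$k$-regular} if $D(j)$ contains $k$ disjoint pairs $y\ne w$ with $\mathcal Q(y,w)\ne0$.

\begin{Lemma}\label{quad}
For every $\beta'>0$ there is $k$ such that, for every $m'$, the following holds with probability tending to one as $\ell\to\infty$. Let $i,i'\in X_\ell$, and let $\Psi_1,\dots,\Psi_4$ be any solutions off $\{i,i'\}$ of the equation $(J-z)\Psi=0$ with $g=0$, taking values in any field containing $\C$. Then at most $\beta'|X_\ell|$ sites $j\in X_\ell$ are $k$-regular and satisfy $\mathcal Q(j,j)=0$.
\end{Lemma}

\pf Fix $i,i'$ and let $\ell\ge m'$. The values of the $\Psi_a$ on $X_\ell$ and on the segments $D(j)$ are linear functions of a vector $\xi$ of $n_0\le C\ell^{d-1}$ parameters. These are the relevant initial values on two low layers, and the values at $i+e_1$ and $i'+e_1$. By the Nullstellensatz, a finite system of polynomial equations and inequations over $\C$ that is solvable in an extension is solvable in $\C$. So it is enough to consider $\xi\in\C^{n_0}$.

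Discard the $j$ within distance $20m'$ of $i$ or $i'$. Divide the others into at most $C(m')^d$ classes, with mutual distances exceeding $20m'$ in each class. Let $j^1,\dots,j^n$ be a class, in order of non-decreasing first coordinate. Condition on everything except the coins in the segments $D(j^r)$, and expose these segments in turn. At step $r$, the values $\Psi_a(y)$, $y\in D(j^r)$, are known functions of $\xi$ before the exposure. The quadratic polynomial $P_r(\xi)=\mathcal Q(j^r,j^r)$ is known after it.

For fixed $\xi$, (\ref{aff}) shows that $P_r(\xi)$ has degree at most two in the coins of $D(j^r)$. The coefficient of $\omega_y\omega_w$, $y\ne w$, is
\[
2R(j^r,y)R(j^r,w)(q_y^1-q_y^0)(q_w^1-q_w^0)\,\mathcal Q(y,w).
\]
Almost surely none of the factors $R$ vanishes. So if $j^r$ is $k$-regular for $\xi$, Theorem \ref{MNV} shows that $P_r(\xi)=0$ with conditional probability at most $\eta$. Here we can take $\eta=\min(\beta',1)/10$ by choosing $k$ large.

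We maintain a finite family of irreducible varieties $V\subset\C^{n_0}$, with repetitions allowed, each carrying an integer score. Initially the family consists of $\C^{n_0}$ with score $0$. At step $r$ every member $V$ is kept and treated as follows.
\begin{itemize}
\item If $P_r\equiv0$ on $V$, and $j^r$ is $k$-regular for some point of $V$, the score of $V$ increases by one.
\item If $P_r\not\equiv0$ on $V$, the components of $V\cap\{P_r=0\}$ join the family, with the score of $V$.
\end{itemize}
Give $V$ the weight $2^{\rm score}\,\eta^{\operatorname{codim}V}\deg V$. For each $V$ the first case has conditional probability at most $\eta$. In the second case the new members have total weight at most $2\eta$ times that of $V$, by B\'ezout's inequality. Hence the expected total weight at the end is at most $(1+3\eta)^n$. Except with probability $e^{-\ell}$, all scores are therefore at most
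\[
\big(3\eta n+\ell+n_0\log(1/\eta)\big)/\log2 .
\]

Now follow an arbitrary point $\xi$ through the family. Start at $\C^{n_0}$, and move to a new component containing $\xi$ whenever $P_r(\xi)=0$ but $P_r\not\equiv0$ on the present variety. This happens at most $n_0$ times. Every other step at which $j^r$ is $k$-regular for $\xi$ and $P_r(\xi)=0$ increases the score. Summing over the classes, we bound the number of sites in question by $5\eta|X_\ell|+C_{\eta,m'}\ell^{d-1}$. This is at most $\beta'|X_\ell|$ for large $\ell$. The exceptional probability, summed over the classes and over $i,i'$, tends to zero. \qed

We can now finish the proof of Theorem \ref{th2}. Choose the parameters in the following order.
\begin{itemize}
\item Take $\beta$ so that the probability $C\beta$ in Lemma \ref{pairs} is at most $\gamma/4$. Put $\beta'=\beta^2/5$ and take $k$ from Lemma \ref{quad}.
\item Put $m'=5km$ and cut each $D(j)$ into $5k$ segments of length $m\ge3$. Call $j$ \emph{spoilt} if $\cA_L(D)$ occurs for one of these segments $D$. By (\ref{deg}) and Markov's inequality we can fix $m$ so that, for any $\ell$ and all large $L$, more than $\beta'|X_\ell|$ sites of $X_\ell$ are spoilt with probability at most $\gamma/4$.
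\item Take $\ell\ge2/\beta$ so that the conclusion of Lemma \ref{quad} fails with probability at most $\gamma/4$.
\end{itemize}
Apply Lemma \ref{pairs} to $\cA_L$ and $X_\ell$. With probability at least $\gamma/4$, the event $\cA_L$ occurs and none of the three exceptional events does. By Fatou's lemma this happens to some typical outcome for infinitely many $L$. Passing to a subsequence, we may assume that $i$, $i'$, $\cJ$ and the set of spoilt sites do not depend on $L$. Use Lemma \ref{alg}(a) at the scale $N$, and put
\[
(\Psi_1,\Psi_2,\Psi_3,\Psi_4)=(e^{g\cdot x}u,\ e^{-g\cdot x}\phi,\ e^{g\cdot x}\psi,\ e^{-g\cdot x}\hat u).
\]
These functions solve the equation with $g=0$ off $\{i,i'\}$, and $\mathcal Q(j,j)=0$ on $\cJ$.

Let $j\in\cJ$ be unspoilt, and let $D$ be one of its $5k$ segments. On $D$, the functions $\Psi_2,\Psi_3$ are linearly independent, because $e^{-\tau_L}$ is not negligible at the scale $N$. So are $\Psi_1,\Psi_3$, by Lemma \ref{alg}(a). Regard the restrictions of the $\Psi_a$ to $D$ as linear forms on $\K^D$. Then $\Psi_3$ does not divide $\Psi_1\Psi_2$, so $\Psi_1\Psi_2+\Psi_3\Psi_4\ne0$. In other words, $\mathcal Q$ does not vanish identically on $D\times D$. Since $\mathcal Q$ has rank at most four, it cannot be diagonal on a union of five such segments. Hence $j$ is $k$-regular.

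The number of unspoilt $j\in\cJ$ is at least $(\beta^2/2-\beta')|X_\ell|>\beta'|X_\ell|$. This contradicts Lemma \ref{quad}, and Theorem \ref{th2} is proved. \qed

\section{Distribution of eigenvalues}\label{s7}

We deduce Theorem \ref{th1}. If $q_0$ is constant, the Fourier transform diagonalizes $J_L$ and $J$. Then $U$ is the potential of the image of the uniform measure under the symbol of $J$. The measures $\nu_L$ have uniformly bounded supports and converge weakly to this image, which implies both assertions. Assume from now on that $q_0$ is not constant.

First fix $z\in\D$, so that $\E$ averages over $q$ only. For $\epsilon>0$ let $U_\epsilon(z)=\frac12\int\log(\epsilon^2+s^2)\,d\mu_z(s)$. Thus $U_\epsilon\downarrow U$ as $\epsilon\downarrow0$. By Theorem \ref{IDS} and the domination of the $\sigma_j$ by the $e^{\kappa_x}$,
\begin{equation}\label{reg}
p_{L,\epsilon}(z):=\frac1{2N}\log\det(\epsilon^2+M^*M)\longrightarrow U_\epsilon(z)\qquad\text{in }L^1(\Pp).
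\end{equation}
Since $p_{L,\epsilon}\ge p_L$, (\ref{pol}) and Fatou's lemma give $\int_\D U_\epsilon^-\le C$ uniformly in $\epsilon$. Also $U\le\E\kappa_0$ on $\D$. So $U\in L^1(\D)$.

Let $G_\ell$ be the Gram matrix of the vectors $(J-z)\delta_x$, with $x$ running over a cube of side $\ell$. We may regard $G_{L-2}$ as a principal submatrix of $M^*M$ of codimension $m=N-(L-2)^d\le2dW$. By interlacing and the same domination,
\[
u_\ell(\epsilon):=\frac1{2\ell^d}\,\E\log\det(\epsilon^2+G_\ell)\longrightarrow U_\epsilon(z)\qquad(\ell\to\infty).
\]
Fischer's determinant inequality gives $u_{k\ell}(\epsilon)\le u_\ell(\epsilon)$ for all $k$, so $u_\ell(\epsilon)\ge U_\epsilon(z)$ for every $\ell$. Taking the infimum over $\epsilon$ and $\ell$, we find
\begin{equation}\label{inf}
U(z)=\inf_\ell\frac1{2\ell^d}\,\E\log\det G_\ell .
\end{equation}

Put $p_L^\circ(z)=N^{-1}\sum_{j>m}\log\sigma_j$. By interlacing, $\det G_{L-2}\le\prod_{j>m}\sigma_j^2$. Hence $\liminf\E p_L^\circ\ge U$ by (\ref{inf}). On the other hand $p_L^\circ\le p_{L,\epsilon}+(m/N)\log(1/\epsilon)$. Together with (\ref{reg}) this yields $\limsup\E|p_L^\circ-U|\le2(U_\epsilon-U)$ wherever $U$ is finite. So $p_L^\circ(z)\to U(z)$ in probability for almost every $z$.

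Now let $z$ be random again, and consider the $m$ omitted terms. Their positive parts add up to at most $m\Xi/N$. Their negative parts add up to $\int_0^\infty\min(m,n(t))\,dt$. Split this integral at $L/\lambda$, $L\lambda^{K_0}$ and $\varepsilon N$, and use Theorem \ref{th2} with $K=K_0+1$. With probability tending to one the integral is at most
\[
\frac{2dN}\lambda+\frac N\lambda+\int_1^{\varepsilon N}\Big(\frac{20N}{t\lambda^2}+1\Big)dt\le\frac{CN}\lambda+\varepsilon N .
\]
As $\varepsilon$ is arbitrary, $p_L(z)-U(z)\to0$ in probability, jointly in $(q,z)$.

Finally, Weyl's inequality between eigenvalues and singular values gives
\begin{equation}\label{tight}
\int\log^+|w|\,d\nu_L(w)\le\Xi/N .
\end{equation}
Hence $\|p_L\|_{L^2(\D)}\le C+C\Xi/N$, which is bounded in probability. Convergence in measure therefore improves to $\|p_L-U\|_{L^1(\D)}\to0$ in probability. For smooth $f$ with compact support it follows that
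\[
\int f\,d\nu_L=\frac1{2\pi}\int p_L\,\Delta f\,d^2z\longrightarrow\frac1{2\pi}\int U\,\Delta f\,d^2z\qquad\text{in probability.}
\]
By (\ref{tight}) no mass escapes to infinity. So $\nu$ is a probability measure, and the convergence extends to all bounded continuous $f$. Theorem \ref{th1} is proved. \qed

\appendix
\section{Appendix}

Apart from textbook facts, the proofs use the four known results below.

\begin{Th}[Littlewood--Offord, Erd\H os \cite{Er}]\label{LO}
Let $q_i$ be finitely many i.i.d.\ non-constant complex random variables, and let $a_i$ be complex numbers of which at least $m$ have modulus $\ge1$. Then
\[
\sup_{w\in\C}\ \Pp\Big(\Big|\sum a_iq_i-w\Big|\le1\Big)\le Cm^{-1/2},
\]
where $C$ depends only on the law of $q_1$.
\end{Th}

In \cite{Er} the variables are random signs and the coefficients are real. To reduce to that case, obtain each $q_i$ by a fair choice between two independent copies, condition on the copies, and take real or imaginary parts.

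\begin{Th}[Meka, Nguyen and Vu {\cite[Theorem 1.7]{MNV}}]\label{MNV}
Let $\omega_y\in\{0,1\}$ be i.i.d.\ and non-constant. Let $P$ be a complex polynomial of degree two in these variables. Suppose that $k$ monomials $\omega_y\omega_w$, $y\ne w$, in pairwise disjoint pairs of variables have non-zero coefficients. Then $\Pp(P=0)\le\eta_k$, where $\eta_k\to0$ depends only on $k$ and on the law of $\omega_y$.
\end{Th}

The cited theorem concerns real multilinear polynomials. It applies after replacing $\omega_y^2$ by $\omega_y$, multiplying $P$ by a suitable constant and taking the real part.

\begin{Th}[hard Lefschetz theorem for products of projective spaces, see \cite{St}]\label{HL}
Let $b_1,\dots,b_d$ be non-negative integers and $2p\le|b|$. In the graded algebra
\[
\C[w_1,\dots,w_d]/(w_1^{b_1+1},\dots,w_d^{b_d+1}),
\]
multiplication by $(w_1+\dots+w_d)^{|b|-2p}$ maps the component of degree $p$ bijectively onto the component of degree $|b|-p$.
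\end{Th}

\begin{Th}\label{IDS}
For every $z\in\C$, the normalized counting measure of the singular values of $J_L-z$ converges weakly to $\mu_z$ with probability one.
\end{Th}

This is the existence of the integrated density of states \cite{PF} for the self-adjoint ergodic difference operator $\left(\begin{smallmatrix}0&J-z\\(J-z)^*&0\end{smallmatrix}\right)$. The boundary conditions alter the matrix by a term of rank $O(L^{d-1})$ and do not affect the limit.

\end{document}
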